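\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\numberwithin{equation}{section}
\def \eps {\epsilon}
\def \rr {\mathbb{R}}
\def \rn {\mathbb{R}^n}
\def \crit {2^{\star}}
\def \hk {H_0^k(B)}
\def \hh {\mathcal{H}}
\def \gr {\mathcal{G}}
\def \ls {\lambda_\star}
\def \ue {u_\eps}
\def \ve {v_\eps}
\def \fe {f_\eps}
\def \re {\rho_\eps}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\begin{document}

\title[The Pucci-Serrin conjecture]{The role of the mass in critical polyharmonic equations and the Pucci-Serrin conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem for
$$(-\Delta)^k u=\lambda u+\frac{|u|^{\crit-2}u}{|x|^s}$$
in the unit ball of $\rn$, where $n>2k$, $0\leq s<2k$ and $\crit=\frac{2(n-s)}{n-2k}$. In 1990, Pucci and Serrin conjectured that, for $s=0$, the dimensions in which there is no nontrivial radial solution for small $\lambda>0$ are exactly $2k<n<4k$. We prove this for all $k$ and $s$, with no restriction on the sign or the energy of the solutions. We also find the optimal range of nonexistence: it ends at the value of $\lambda$ where the mass of the Green's function changes sign. Following a scheme of Ghoussoub and Robert, we insert a sharp pointwise estimate into a Pohozaev identity. Sign-changing solutions are handled by a comparison argument, which produces a positive solution out of any nontrivial radial one.
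\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be the unit ball of $\rn$, let $k\geq 1$ be an integer with $n>2k$, and let $\hk$ be the closure of $C_c^\infty(B)$ under the norm given by $\Vert u\Vert^2=\int_B u(-\Delta)^ku\,dx$, where $\Delta=\sum_i\partial_{ii}$. For $s\in[0,2k)$ we put $\crit:=\frac{2(n-s)}{n-2k}$. By the Hardy-Sobolev inequality of order $k$, the space $\hk$ embeds into $L^{\crit}(B,|x|^{-s}dx)$, and the embedding is not compact. We are interested in the weak solutions of
\begin{equation}\label{eq:main}
(-\Delta)^ku=\lambda u+\frac{|u|^{\crit-2}u}{|x|^s}\ \hbox{ in }B,\qquad u\in\hk,
\end{equation}
and in the associated best constant
\begin{equation}\label{def:mu}
\mu_{s,\lambda}:=\inf\left\{\frac{\Vert u\Vert^2-\lambda\int_Bu^2\,dx}{\left(\int_B|x|^{-s}|u|^{\crit}dx\right)^{2/\crit}};\ u\in\hk\setminus\{0\}\hbox{ radial}\right\}.
\end{equation}
We write $\lambda_1$ for the first eigenvalue of $(-\Delta)^k$ on $\hk$. It has a positive radial eigenfunction \cite[Chapter 3]{ggs}.

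Take first $k=1$ and $s=0$. Brezis and Nirenberg \cite{bn} discovered that \eqref{eq:main} has a positive solution for every $\lambda\in(0,\lambda_1)$ when $n\geq4$, whereas for $n=3$ there is no nontrivial radial solution until $\lambda$ exceeds $\lambda_1/4$. Pucci and Serrin \cite{ps2} asked how this phenomenon depends on the order. They called the dimension $n$ \emph{critical} if there is $\lambda_0>0$ such that \eqref{eq:main} has no nontrivial radial solution for $\lambda<\lambda_0$. They conjectured that, for $s=0$, the critical dimensions are precisely
$$n=2k+1,\ \dots,\ 4k-1.$$

That the dimensions $n\geq4k$ are not critical follows from the existence results of Edmunds-Fortunato-Jannelli \cite{efj}, Grunau \cite{g1} and Gazzola \cite{ga}. The open part of the conjecture is nonexistence. Pucci and Serrin proved it for $n=2k+1$ and for $k=2$. Bernis and Grunau \cite{bg,g2} reached further ranges, among them $n\leq 2k+5$ for $k\geq3$, through increasingly elaborate integral identities. To our knowledge, the whole range $2k<n<4k$ has been covered only under additional assumptions. Grunau \cite{g3} treated positive solutions. Robert \cite{ro} treated radial solutions obeying a given bound on the energy, with $\lambda_0$ depending on that bound. The case $\lambda=0$ is due to Lazzo-Schmidt \cite{ls}, and the problem with $s>0$ was studied by Jannelli-Loiudice \cite{jl}. Our first result is the conjecture in full.

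\begin{thm}\label{th:ps}
Let $k\geq1$, $n>2k$ and $s\in[0,2k)$. The dimension $n$ is critical if and only if $n<4k$.
\end{thm}

We obtain more, namely the optimal value of $\lambda_0$. As far as we know, it had been determined only for $k=1$, even among positive solutions. For $0\leq\lambda<\lambda_1$, let $\gr_\lambda$ be the Green's function of $(-\Delta)^k-\lambda$ on $B$, with Dirichlet conditions and pole at $0$. We check in Section \ref{sec:green} that, if $n<4k$ or $\lambda=0$,
\begin{equation}\label{def:mass}
\gr_\lambda(x)=\frac{c_{n,k}}{|x|^{n-2k}}+m(\lambda)+o(1)\quad\hbox{as }x\to0,
\end{equation}
where $c_{n,k}>0$. The number $m(\lambda)$ is the \emph{mass}. When $n<4k$, it is a strictly increasing function of $\lambda$ that vanishes at exactly one point of $(0,\lambda_1)$. We set
$$\ls:=\left\{\begin{array}{ll}\hbox{the zero of }m&\hbox{ if }2k<n<4k,\\ 0&\hbox{ if }n\geq4k.\end{array}\right.$$
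This number does not depend on $s$. For $k=1$ and $n=3$, one has $4\pi m(\lambda)=-\sqrt\lambda\cot\sqrt\lambda$, so that $\ls=\pi^2/4$ is the Brezis-Nirenberg value.

\begin{thm}\label{th:sharp}
Let $k\geq1$, $n>2k$ and $s\in[0,2k)$.
\begin{itemize}
\item[(i)] If $\lambda\leq\ls$, the only radial solution of \eqref{eq:main} is $u\equiv0$.
\item[(ii)] If $\ls<\lambda<\lambda_1$, then $\mu_{s,\lambda}$ is achieved by a positive radial solution of \eqref{eq:main}.
\end{itemize}
\end{thm}

Theorem \ref{th:ps} is an immediate consequence of Theorem \ref{th:sharp}. The main obstacle in (i) is that radial solutions may change sign any number of times. When $k=1$, the restriction of such a solution to its first nodal ball is a positive solution. When $k\geq2$, this restriction violates the boundary conditions. The next theorem, proved in Section \ref{sec:sign}, provides a substitute.

\begin{thm}\label{th:sign}
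Let $k\geq1$, $n>2k$, $s\in[0,2k)$ and $\lambda\geq0$. If \eqref{eq:main} has a nontrivial radial solution, then it has a positive radial solution for some value $\lambda'\in[0,\lambda]$ of the parameter.
\end{thm}

For positive solutions we follow Ghoussoub and Robert \cite{gr}. These authors had to decide whether a Hardy-Sobolev constant is achieved without knowing the extremals of the model problem. They took subcritical minimizers, bounded them pointwise by a Green's function, and deduced from the Pohozaev identity that blow-up imposes a sign on one number, the mean curvature at the singular point. Here that number is the mass. Our subcritical problem is
\begin{equation}\label{eq:sub}
(-\Delta)^k\ue=\lambda\ue+|x|^{\eps-s}\ue^{\crit-1}\ \hbox{ in }B,\qquad \ue\in\hk,\qquad \ue>0,
\end{equation}
and blow-up is described as follows, with no assumption on the energy.

\begin{thm}\label{th:blow}
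Let $k\geq1$, $n>2k$, $s\in[0,2k)$ and $0\leq\lambda<\lambda_1$. Let $\ue$ be radial solutions of \eqref{eq:sub}, along a sequence $\eps\to0^+$, that tend to $0$ locally uniformly in $\overline B\setminus\{0\}$. Put $M_\eps:=\int_B|x|^{\eps-s}\ue^{\crit-1}dx$. Then $n<4k$ or $\lambda=0$. Moreover, $\ue/M_\eps\to\gr_\lambda$ pointwise in $B\setminus\{0\}$, and
$$\lim_{\eps\to0}\frac{\eps}{M_\eps^2}\int_B|x|^{\eps-s}\ue^{\crit}\,dx=-(n-s)\,m(\lambda).$$
\end{thm}

Part (ii) of Theorem \ref{th:sharp} follows from this formula. The kernel estimate behind it is sharp and applies to every positive radial solution, whether or not it concentrates. This is why the same obstruction also gives part (i) up to the endpoint $\ls$.

When $s=0$, the moving plane method allows us to remove the symmetry assumption on positive solutions. We also get the best $L^2$ remainder in the Sobolev inequality of order $k$ on the ball. The existence of such a remainder for $n<4k$ was proved by Gazzola-Grunau \cite{gg}.

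\begin{coro}\label{coro}
Let $k\geq 1$, $n>2k$ and $s=0$. Then \eqref{eq:main} has a positive solution if and only if $\ls<\lambda<\lambda_1$. Moreover, if $S$ is the best Sobolev constant of order $k$ in $\rn$, then
$$\Vert u\Vert^2\geq S\left(\int_B|u|^{\crit}dx\right)^{2/\crit}+\ls\int_Bu^2\,dx\quad\hbox{for all }u\in\hk,$$
and $\ls$ cannot be replaced by a larger number.
\end{coro}

Several other ideas used below have a history. Asymptotic formulas like that of Theorem \ref{th:blow} go back to Atkinson-Peletier \cite{ap}, Brezis-Peletier \cite{bp} and Han \cite{ha}. The link between the sign of the mass and the existence of minimizers appears in Schoen \cite{sc} and Druet \cite{dr}. Jannelli \cite{ja} related critical dimensions to the square integrability of the Green's function. Our kernel $G$ is a radial form of Boggio's formula \cite{bo}, and testing a positive solution against a positive polyharmonic function is the device of \cite{g3}. The sign count of Step 3.1 is a half-line version of a classical parity argument for two-term differential equations, for which see Nehari \cite{ne} and Elias \cite{el}. Dalmasso \cite{da} compared radial solutions that agree at the origin in order to prove uniqueness for pure powers.

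\section{Reduction to an equation on the half-line}\label{sec:red}

Throughout the paper, $\omega$ is the area of the unit sphere, $D=d/dt$, and
$$a:=\frac{n-2k}{2},\qquad a_j:=a+2(j-1),\qquad E(t):=e^{-2kt},$$
$$A:=\prod_{j=1}^k(D+a_j),\qquad P:=\prod_{j=1}^k(a_j^2-D^2).$$
Note that $n<4k$ if and only if $a<k$. Integrals without a specified domain are taken over $(0,\infty)$. Functions on the half-line are extended by $0$ to $t<0$. We let $\hh:=H^k_0(0,\infty)$. By Plancherel's theorem, $\int(Av)^2$ is the square of an equivalent norm on $\hh$. Elements of $\hh$ are continuous and tend to $0$ at infinity. Bounded subsets of $\hh$ are uniformly bounded and equicontinuous.

\step{2.1} To a radial function $u=u(r)$ we associate
$$v(t):=e^{-at}u(e^{-t}).$$
Iterating $\Delta r^\gamma=\gamma(\gamma+n-2)r^{\gamma-2}$ gives $(-\Delta)^ku=r^{-a-2k}Pv$. Hence, for radial $u\in C_c^\infty(B\setminus\{0\})$,
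$$\Vert u\Vert^2=\omega\int(Av)^2,\qquad\int_Bu^2dx=\omega\int Ev^2,\qquad\int_B\frac{|u|^{\crit}}{|x|^s}dx=\omega\int|v|^{\crit}.$$
Since $n>2k$, such functions are dense among the radial elements of $\hk$. So $u\mapsto v$ is an isomorphism from the radial part of $\hk$ onto $\hh$, and the identities extend to it. The radial solutions of \eqref{eq:main} correspond to the solutions of
\begin{equation}\label{eq:v}
Pv=\lambda Ev+e^{-\eps t}|v|^{\crit-2}v,\qquad v\in\hh,
\end{equation}
with $\eps=0$. Those of \eqref{eq:sub} correspond to the positive solutions of \eqref{eq:v} with $\eps>0$.

\step{2.2} We invert $P$. For $t\geq0$, let
$$b(t):=\beta e^{-at}(1-e^{-2t})^{k-1},\qquad\beta:=\frac1{2^{k-1}(k-1)!}.$$
This function is a linear combination of the $e^{-a_jt}$, and $b(t)\sim t^{k-1}/(k-1)!$ as $t\to0^+$. Therefore $Ab=\delta_0$ in $\mathcal D'(\rr)$, and $Pb=0$ on $(0,\infty)$. If $g\in L^2(0,\infty)$, then $Kg:=b*g$ belongs to $H^k(\rr)$ and vanishes for $t<0$. Thus $K$ is the inverse of $A:\hh\to L^2(0,\infty)$.

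For $f\in L^2(0,\infty)$, the weak form of $Pv=f$ in $\hh$ reads $Av=K^*f$. Its unique solution is then $v=Gf:=KK^*f$, and the kernel of $G$ is
$$G(t,\tau)=\int b(t-y)b(\tau-y)\,dy.$$
This kernel is symmetric, and it is positive for $t,\tau>0$. If $f$ is also continuous on $[0,\infty)$, then $Gf\in C^{2k}([0,\infty))$. A change of variable gives
\begin{equation}\label{eq:shift}
G(t+h,\tau+h)=G(t,\tau)+\int_0^hb(t+y)b(\tau+y)\,dy\qquad(h\geq0).
\end{equation}

\step{2.3} For $\tau>0$ we put $g_\tau:=G(\cdot,\tau)/b(\tau)$, and we let
$$\Gamma_0(t):=\int_0^tb(t-y)e^{ay}\,dy=e^{at}\int_0^tb(y)e^{-ay}\,dy.$$
We claim that
\begin{equation}\label{eq:mono}
g_\tau(t)\uparrow\Gamma_0(t)\ \hbox{ as }\tau\uparrow\infty,\qquad\hbox{and}\qquad g_\tau(t)<\Gamma_0(t)\ \hbox{ if }t>\tau.
\end{equation}
Here and below, the arrow $\uparrow$ includes the statement that the quantity is nondecreasing on the whole range $\tau>0$. To prove the claim, write
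$$g_\tau(t)=\int_0^{\min(t,\tau)}b(t-y)e^{ay}\left(\frac{1-e^{2y}e^{-2\tau}}{1-e^{-2\tau}}\right)^{k-1}dy.$$
For $\tau>y>0$, the quotient in parentheses is positive and increases to $1$ with $\tau$. This proves \eqref{eq:mono}.

We record three consequences. With $c_0:=\int b(y)e^{-ay}dy$, the definition of $\Gamma_0$ gives
\begin{equation}\label{eq:Gamma0}
\Gamma_0'=a\Gamma_0+b,\qquad\Gamma_0\leq c_0e^{at},\qquad\Gamma_0(t)=c_0e^{at}-\frac{\beta+o(1)}{2a}e^{-at}\ \hbox{ as }t\to\infty.
\end{equation}
Next, $G(t,\tau)\leq\Gamma_0(t)b(\tau)$, so that by symmetry
\begin{equation}\label{eq:Gexp}
G(t,\tau)\leq Ce^{-a|t-\tau|}.
\end{equation}
Finally, $Gf(t)=b(t)\int g_tf$. So, whenever $\Gamma_0f$ is integrable,
\begin{equation}\label{eq:lim}
|Gf|\leq b\int\Gamma_0|f|\qquad\hbox{and}\qquad\lim_{t\to\infty}\frac{Gf(t)}{b(t)}=\int\Gamma_0f.
\end{equation}

\section{From sign-changing solutions to positive solutions}\label{sec:sign}

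In this section we prove Theorem \ref{th:sign}. In terms of the ball, the idea is to drop the last Dirichlet condition and to prescribe $u(0)$ instead. The new problem has at most one radial solution. On the other hand, if no positive solution exists up to the parameter $\lambda$, a fixed point argument gives a solution of the new problem that violates the dropped condition.

\step{3.1} Let $Q\geq0$ be continuous and integrable on $[0,\infty)$, and let $z\in C^{2k}([0,\infty))$ satisfy
\begin{equation}\label{eq:z}
Pz=Qz,\qquad z^{(j)}(0)=0\ \hbox{ for }0\leq j\leq k-2,\qquad z(t)=o(e^{-at})\ \hbox{ as }t\to\infty.
\end{equation}
We claim that $z\equiv0$.

\begin{proof}
Suppose that $z\not\equiv0$. We use Levinson's theorem \cite[Chapter 3, Theorem 8.1]{cl} in the following form. If a constant matrix $N$ has distinct real eigenvalues $\gamma$, with eigenvectors $p_\gamma$, and if $R(t)$ is integrable, then $Y'=(N+R(t))Y$ has a basis of solutions of the form $e^{\gamma t}(p_\gamma+o(1))$.

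The characteristic roots $\pm a_j$ of $P$ are real and distinct. Hence there are a root $\gamma$ and a constant $c\neq0$ such that
$$z^{(j)}(t)=(c\gamma^j+o(1))e^{\gamma t}\qquad(0\leq j\leq2k-1).$$
By \eqref{eq:z} we have $\gamma<-a$, so all these derivatives are $o(e^{-at})$. Also, $z$ has no large zero. Its zeros cannot accumulate at a finite point, since by Rolle's theorem all its Cauchy data would vanish there. So $z$ has finitely many zeros.

Given integers $i\leq j$, say that a function $y$ \emph{has the pattern} $[i,j]$ if there are points $0<t_i<\dots<t_j$ with $(-1)^ly(t_l)>0$ for $i\leq l\leq j$. Suppose that $y\in C^1([0,\infty))$ has this pattern, and let $\sigma\in\rr$. We apply the mean value theorem to $e^{\sigma t}y$. It gives points $t'_l$ at which $(-1)^l(D+\sigma)y>0$, located as follows:
\begin{itemize}
\item $t'_l\in(t_{l-1},t_l)$ for $i+1\leq l\leq j$;
\item $t'_i\in(0,t_i)$, provided that $y(0)=0$;
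\item $t'_{j+1}\in(t_j,\infty)$, provided that $e^{\sigma t}y(t)\to0$ at infinity.
\end{itemize}

Let $\sigma_1<\dots<\sigma_{2k}$ be the numbers $\pm a_j$, so that $\sigma_{k+1}=a$. Put $y_0:=z$ and $y_p:=(D+\sigma_p)y_{p-1}$. Then
$$y_{p-1}(0)=0\ \hbox{ for }p\leq k-1,\qquad e^{\sigma_pt}y_{p-1}(t)\to0\ \hbox{ for }p\leq k+1.$$
Since $z$ has finitely many zeros, it has a pattern $[i,j]$ with $j-i$ maximal. By induction on $p$, the function $y_p$ has the pattern
$$\big[\,i+\max(p-k+1,0),\ j+\min(p,k+1)\,\big],$$
and none of these intervals is empty. In particular, $y_{2k}=(-1)^kQz$ has the pattern $[i+k+1,j+k+1]$. As $Q\geq0$, it follows that $z$ has the pattern $[i+1,j+1]$.

We now have two alternating sequences of points for $z$, of the same length, that start with opposite signs. Placing the smaller of the two starting points in front of the other sequence gives a longer one. This contradicts the maximality of $j-i$.
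\end{proof}

\step{3.2} Let $\lambda\geq0$ and $F(w):=\lambda Ew+|w|^{\crit-2}w$. We claim that for each $\ell>0$ there are a continuous function $w$ and numbers $\theta\in(0,1]$ and $c\geq0$ such that
\begin{equation}\label{eq:fix}
w=\theta\,GF(w)+cb,\qquad0\leq w\leq\ell b,\qquad\lim_{t\to\infty}\frac{w(t)}{b(t)}=\ell,\qquad(1-\theta)c=0.
\end{equation}

\begin{proof}
Let $\mathcal C$ be the set of continuous functions $w$ on $[0,\infty)$ with $0\leq w\leq\ell b$. It is convex, and closed for the uniform norm. On $\mathcal C$ we have $0\leq F(w)\leq Ce^{-(a+\eta)t}$, where $\eta:=\min(2k,(\crit-2)a)>0$. Hence $w\mapsto F(w)\in L^2$ and $w\mapsto L(w):=\int\Gamma_0F(w)$ are bounded and continuous on $\mathcal C$. Define
$$\theta(w):=\frac{\ell}{\max(\ell,L(w))},\qquad c(w):=\ell-\theta(w)L(w),$$
$$\Psi(w):=\theta(w)\,GF(w)+c(w)b.$$
Then $c(w)\geq0$ and $(1-\theta(w))c(w)=0$. By \eqref{eq:lim}, we have $0\leq\Psi(w)\leq\ell b$, and $\Psi(w)/b\to\ell$ at infinity.

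Since $G$ is bounded from $L^2$ to $\hh$, the map $\Psi:\mathcal C\to\mathcal C$ is continuous and its image is equicontinuous. The image also decays uniformly at infinity, so it is relatively compact. Schauder's theorem gives a fixed point, which satisfies \eqref{eq:fix}.
\end{proof}

\step{3.3} We prove Theorem \ref{th:sign}. Let $v\not\equiv0$ solve \eqref{eq:v} with $\eps=0$ and $\lambda\geq0$, that is $v=GF(v)$. By Proposition \ref{prop:app} of the Appendix, $|v|\leq Cb$ and $\ell:=\lim_{t\to\infty}v/b$ exists. If $\ell=0$, then Step 3.1 with $Q=\lambda E+|v|^{\crit-2}$ gives $v\equiv0$. So $\ell\neq0$. Replacing $v$ by $-v$ if necessary, we assume that $\ell>0$. Let $w,\theta,c$ be given by Step 3.2 for this $\ell$.

Suppose that $c>0$. Then $\theta=1$, and $z:=w-v$ satisfies
$$z=G(Qz)+cb,\qquad Q:=\lambda E+(\crit-1)\int_0^1|v+\sigma z|^{\crit-2}\,d\sigma.$$
The function $Q$ is continuous, nonnegative and exponentially decaying. We have $Pb=0$ and $b^{(j)}(0)=0$ for $j\leq k-2$, and $z/b\to0$ at infinity. So \eqref{eq:z} holds, and Step 3.1 gives $z\equiv0$. But then $cb\equiv0$, which is absurd.

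Hence $c=0$ and $w=\theta\,GF(w)\in\hh$. As $w\geq0$, $w\not\equiv0$ and the kernel $G$ is positive, $w$ is positive. The function $\theta^{1/(\crit-2)}w$ solves \eqref{eq:v} with $\eps=0$ and with $\lambda':=\theta\lambda$ in place of $\lambda$. This proves Theorem \ref{th:sign}.

\section{Green's function estimates and the mass}\label{sec:green}

In this section and the next two, we assume that $0\leq\lambda<\lambda_1$. The form
$$I_\lambda(v):=\int(Av)^2-\lambda\int Ev^2$$
is then coercive on $\hh$. For $f\in L^2(0,\infty)$, we denote by $G_\lambda f$ the solution in $\hh$ of $Pv-\lambda Ev=f$. The operator $G_\lambda$ is bounded and symmetric on $L^2(0,\infty)$. We first show that it inherits the monotonicity \eqref{eq:mono}.

\begin{prop}\label{prop:kernel}
The operator $G_\lambda$ has a kernel of the form
\begin{equation}\label{eq:kernel}
G_\lambda(t,\tau)=G(t,\tau)+b(t)b(\tau)\Lambda_\lambda(t,\tau),
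\end{equation}
where $\Lambda_\lambda\geq0$ is nondecreasing in each variable and $\Lambda_0\equiv0$. Moreover,
\begin{equation}\label{eq:mono2}
\frac{G_\lambda(t,\tau)}{b(\tau)}\uparrow\Gamma_\lambda(t)\quad\hbox{as }\tau\uparrow\infty,
\end{equation}
where $\Gamma_\lambda=\Gamma_0+\lambda G(E\Gamma_\lambda)$ and $\Gamma_0\leq\Gamma_\lambda\leq C_\lambda e^{at}$. If $n<4k$ and $\lambda>0$, then
\begin{equation}\label{eq:J}
\Lambda_\lambda(t,\tau)<J(\lambda):=\lambda\int E\,\Gamma_0\Gamma_\lambda<\infty\qquad\hbox{for all }t,\tau>0.
\end{equation}
\end{prop}

\begin{proof}
Let $L^2_E:=L^2((0,\infty),E\,dt)$, with scalar product $\langle\cdot,\cdot\rangle_E$, and let $Tw:=G(Ew)$. The operator $T$ is bounded from $L^2_E$ to $\hh\subset L^\infty$. On $L^2_E$ it is symmetric and nonnegative, with norm $1/\lambda_1$. Through its kernel it also acts on nonnegative measurable functions, and it preserves their order.

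The Neumann series $G_\lambda=\sum_{j\geq0}\lambda^jT^jG$ gives \eqref{eq:kernel}, with
$$\frac{G_\lambda(\cdot,\tau)}{b(\tau)}=\sum_{j\geq0}\lambda^jT^jg_\tau,\qquad\Lambda_\lambda(t,\tau)=\sum_{j\geq0}\lambda^{j+1}\langle g_t,T^jg_\tau\rangle_E.$$
By \eqref{eq:mono} and monotone convergence, $\Lambda_\lambda$ is nondecreasing in each variable and \eqref{eq:mono2} holds with $\Gamma_\lambda:=\sum_{j\geq0}\lambda^jT^j\Gamma_0$. This function satisfies $\Gamma_\lambda=\Gamma_0+\lambda T\Gamma_\lambda$.

We now bound $\Gamma_\lambda$. Suppose that $0\leq w\leq Ce^{\gamma t}$ with $0\leq\gamma\leq a$, and put $\gamma':=\max(\gamma-2k,0)<a$. Then \eqref{eq:Gexp} gives $Tw\leq C'e^{\gamma't}$. Starting from \eqref{eq:Gamma0}, we see that each $T^j\Gamma_0$ is $O(e^{at})$, and that $T^{j_0}\Gamma_0$ is bounded for some $j_0$. It then belongs to $L^2_E$, so $\Vert T^j\Gamma_0\Vert_\infty\leq C\lambda_1^{-j}$ for $j>j_0$. Summing over $j$ gives $\Gamma_\lambda\leq C_\lambda e^{at}$.

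Finally, let $n<4k$ and $\lambda>0$. Since $a<k$, both $\Gamma_0$ and $\Gamma_\lambda$ belong to $L^2_E$, and
\begin{equation}\label{eq:series}
J(\lambda)=\sum_{j\geq0}\lambda^{j+1}\langle\Gamma_0,T^j\Gamma_0\rangle_E<\infty.
\end{equation}
By \eqref{eq:mono}, each term of this series dominates the corresponding term of $\Lambda_\lambda(t,\tau)$, strictly for $j=0$. This proves \eqref{eq:J}.
\end{proof}

We set $J(0):=0$ in every dimension, and we identify the mass.

\begin{prop}\label{prop:mass}
We have $\gr_\lambda(x)=\frac\beta\omega|x|^{-a}\Gamma_\lambda(-\ln|x|)$. If $n<4k$ or $\lambda=0$, then \eqref{def:mass} holds with
\begin{equation}\label{eq:mass}
m(\lambda)=\frac{\beta^2}{\omega}\left(J(\lambda)-\frac1{2a}\right).
\end{equation}
If $n<4k$, then $m$ is continuous and strictly increasing on $[0,\lambda_1)$, with $m(0)<0$ and $m(\lambda)\to+\infty$ as $\lambda\to\lambda_1$.
\end{prop}

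\begin{proof}
Let $\phi\in C_c^\infty(B\setminus\{0\})$ be radial, and let $u\in\hk$ solve $(-\Delta)^ku-\lambda u=\phi$. Then $u$ is smooth and radial. It corresponds to $v=G_\lambda f$ with $f(t)=e^{-(a+2k)t}\phi(e^{-t})$. By \eqref{eq:mono2} and the symmetry of the kernel,
$$u(0)=\beta\lim_{t\to\infty}\frac{v(t)}{b(t)}=\beta\int\Gamma_\lambda f=\frac\beta\omega\int_B|x|^{-a}\Gamma_\lambda(-\ln|x|)\,\phi(x)\,dx.$$
As $\gr_\lambda$ is radial, this is the first assertion. If $n<4k$ or $\lambda=0$, then
$$\Gamma_\lambda(t)-\Gamma_0(t)=\lambda b(t)\int Eg_t\Gamma_\lambda=\big(\beta J(\lambda)+o(1)\big)e^{-at}\quad\hbox{as }t\to\infty.$$
Together with \eqref{eq:Gamma0}, this gives \eqref{def:mass} and \eqref{eq:mass}.

Let $n<4k$. The power series \eqref{eq:series} has positive coefficients, so $J$ is continuous and strictly increasing on $[0,\lambda_1)$. Let $\varphi_1>0$ satisfy $T\varphi_1=\varphi_1/\lambda_1$ and $\langle\varphi_1,\varphi_1\rangle_E=1$. Since $T$ is symmetric and nonnegative,
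$$J(\lambda)\geq\frac{\lambda\,\langle\Gamma_0,\varphi_1\rangle_E^2}{1-\lambda/\lambda_1},$$
and the right-hand side tends to $+\infty$ as $\lambda\to\lambda_1$.
\end{proof}

Thus $\ls$ is well defined. From \eqref{eq:J}, \eqref{eq:mass} and $\Lambda_0\equiv0$ we obtain, in every dimension,
\begin{equation}\label{eq:below}
2a\,\Lambda_\lambda(t,\tau)<1\qquad\hbox{for all }t,\tau>0\hbox{ and }0\leq\lambda\leq\ls.
\end{equation}

\section{The subcritical problem}\label{sec:sub}

For $\eps\geq0$, we let
$$|v|_\eps:=\left(\int e^{-\eps t}|v|^{\crit}\right)^{1/\crit},\qquad\nu_\eps:=\inf_{v\in\hh\setminus\{0\}}\frac{I_\lambda(v)}{|v|_\eps^2}.$$
By Step 2.1, the minimizers for $\nu_0$ correspond to those for $\mu_{s,\lambda}$. Since $|v|_\eps$ increases to $|v|_0$ as $\eps$ decreases to $0$, we have $\nu_\eps\to\nu_0>0$.

\begin{prop}\label{prop:sub}
For $\eps>0$, the infimum $\nu_\eps$ is achieved by a positive solution $\ve$ of \eqref{eq:v}. Along a sequence $\eps\to0$, the functions $\ve$ converge locally uniformly on $[0,\infty)$ to some $v_0\in\hh$. If $v_0\not\equiv0$, then $v_0$ is a positive solution of \eqref{eq:v} with $\eps=0$, and it achieves $\nu_0$.
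\end{prop}

\begin{proof}
A weakly convergent sequence in $\hh$ is uniformly bounded and converges locally uniformly. So $|\cdot|_\eps$ is weakly sequentially continuous for $\eps>0$, and $\nu_\eps$ is achieved. A suitable multiple $\ve$ of a minimizer solves \eqref{eq:v}, and then
$$|\ve|_\eps^{\crit-2}=\nu_\eps,\qquad I_\lambda(\ve)=\nu_\eps^{\crit/(\crit-2)}.$$

Put $f:=e^{-\eps t}|\ve|^{\crit-2}\ve$, so that $\ve=G_\lambda f$, and let $w:=G_\lambda|f|$. H\"older's inequality gives $I_\lambda(w)=\int|f|w\leq|\ve|_\eps^{\crit-1}|w|_\eps$. If $\ve$ changed sign, the positivity of the kernel would give $w>|\ve|$ on $(0,\infty)$, and hence
$$\frac{I_\lambda(w)}{|w|_\eps^2}\leq\frac{|\ve|_\eps^{\crit-1}}{|w|_\eps}<\nu_\eps.$$
This is impossible. We may thus assume that $\ve\geq0$, and then $\ve=G_\lambda f>0$.

As $\eps\to0$, the $\ve$ stay bounded in $\hh$. A sequence of them converges weakly and locally uniformly to some $v_0\geq0$, which solves \eqref{eq:v} with $\eps=0$. If $v_0\not\equiv0$, then $v_0=G_\lambda(v_0^{\crit-1})>0$. The equation and Fatou's lemma give $I_\lambda(v_0)/|v_0|_0^2=|v_0|_0^{\crit-2}\leq\nu_0$, so $v_0$ is a minimizer.
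\end{proof}

\section{Pointwise estimate and blow-up analysis}\label{sec:blow}

We now describe positive solutions that vanish in the limit. They need not be minimizers.

\begin{prop}\label{prop:blow}
Let $\ve$ be positive solutions of \eqref{eq:v}. Put $\fe:=e^{-\eps t}\ve^{\crit-1}$ and $\re:=\int b\fe$. Then
\begin{equation}\label{eq:strong}
\ve\leq\re\,\Gamma_\lambda\quad\hbox{on }(0,\infty).
\end{equation}
If $\ve\to0$ locally uniformly on $[0,\infty)$ as $\eps\to0$, then
\begin{equation}\label{eq:conv}
\frac{\ve}{\re}\to\Gamma_\lambda\ \hbox{ pointwise},\qquad\frac\beta{\re}\int e^{-at}\fe\to1.
\end{equation}
\end{prop}

\begin{proof}
Estimate \eqref{eq:strong} follows from $\ve=G_\lambda\fe$ and \eqref{eq:mono2}. Assume that $\ve\to0$ locally uniformly, and fix $R>0$. By \eqref{eq:strong},
$$\int_0^R\fe\leq\re\,\sup_{[0,R]}\ve^{\crit-2}\int_0^R\Gamma_\lambda=o(\re).$$
Hence $\int_R^\infty b\fe=(1+o(1))\re$. Using \eqref{eq:mono2} again, we get for each $t>0$
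$$\ve(t)\geq\frac{G_\lambda(t,R)}{b(R)}\int_R^\infty b\fe=(1+o(1))\,\re\,\frac{G_\lambda(t,R)}{b(R)}.$$
The formula for $b$ also gives
$$\re\leq\beta\int e^{-at}\fe\leq o(\re)+(1-e^{-2R})^{1-k}\re.$$
We let $\eps\to0$ and then $R\to\infty$ to obtain \eqref{eq:conv}.
\end{proof}

\section{Pohozaev identities and proofs of the main results}\label{sec:poho}

Dilations of the ball correspond to translations in $t$. For $f\in H^1_0(0,\infty)$ and $h\geq0$, let $f_h:=f(\cdot-h)$. Then $(f_h-f)/h\to-f'$ in $L^2$ as $h\to0^+$. For $0\leq\lambda<\lambda_1$, the operator $G_\lambda$ is bounded and symmetric on $L^2$, and therefore
\begin{equation}\label{eq:deriv}
\frac{d}{dh}\Big|_{h=0^+}\iint G_\lambda(t+h,\tau+h)f(t)f(\tau)\,dt\,d\tau=-2\int f'\,G_\lambda f=2\int f\,(G_\lambda f)'.
\end{equation}
Taking $\lambda=0$ and using \eqref{eq:shift}, we find that
\begin{equation}\label{eq:poho0}
\left(\int bf\right)^2=2\int f\,(Gf)'\qquad\hbox{for all }f\in H^1_0(0,\infty).
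\end{equation}

\step{7.1} Let $\lambda\in\rr$ and $\eps\geq0$. We claim that every solution $v$ of \eqref{eq:v} satisfies
\begin{equation}\label{eq:poho}
\left(\int b\,Pv\right)^2-2k\lambda\int Ev^2=\frac{2\eps}{\crit}\int e^{-\eps t}|v|^{\crit}.
\end{equation}
Since $\crit>2$ and $v$ is bounded, the right-hand side of \eqref{eq:v} belongs to $H^1_0(0,\infty)$. We apply \eqref{eq:poho0} to $f=Pv$ and get
$$\left(\int b\,Pv\right)^2=\lambda\int E\,(v^2)'+\frac2{\crit}\int e^{-\eps t}\big(|v|^{\crit}\big)'.$$
An integration by parts gives \eqref{eq:poho}.

\step{7.2} Let $n<4k$ and $0\leq\lambda<\lambda_1$. We claim that
\begin{equation}\label{eq:pohoG}
\left(1+\lambda\int bE\Gamma_\lambda\right)^2-2k\lambda\int E\Gamma_\lambda^2=1-2aJ(\lambda).
\end{equation}
Put $f:=\lambda E\Gamma_\lambda$. As $a<k$, we have $f\in L^2$, so $\Gamma_\lambda-\Gamma_0=Gf\in\hh$. With \eqref{eq:Gamma0}, this shows that $f\in H^1_0(0,\infty)$ and that $(Gf)'=\Gamma_\lambda'-a\Gamma_0-b$. Since $E\Gamma_\lambda^2$ vanishes at $0$ and at infinity, \eqref{eq:poho0} yields
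$$\left(\int bf\right)^2=2k\lambda\int E\Gamma_\lambda^2-2aJ(\lambda)-2\int bf.$$
This is \eqref{eq:pohoG}.

\step{7.3} We prove Theorem \ref{th:blow}. Let $\ve$ correspond to $\ue$. Then $\ve\to0$ locally uniformly on $[0,\infty)$, so Proposition \ref{prop:blow} applies. We divide \eqref{eq:poho} by $\re^2$:
\begin{equation}\label{eq:ratio}
\frac{2\eps}{\crit\re^2}\int e^{-\eps t}\ve^{\crit}=\left(1+\lambda\int bE\frac{\ve}{\re}\right)^2-2k\lambda\int E\left(\frac{\ve}{\re}\right)^2.
\end{equation}
The function $bE\Gamma_\lambda$ is integrable in every dimension. By \eqref{eq:strong}, \eqref{eq:conv} and Fatou's lemma,
$$\int bE\frac{\ve}{\re}\to\int bE\Gamma_\lambda<\infty,\qquad\int E\left(\frac{\ve}{\re}\right)^2\to\int E\Gamma_\lambda^2\in(0,+\infty].$$
If $n\geq4k$, the last integral is infinite, because $\Gamma_\lambda\geq\Gamma_0\sim c_0e^{at}$ and $a\geq k$. The left-hand side of \eqref{eq:ratio} is positive, so $\lambda=0$ in that case.

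Thus $n<4k$ or $\lambda=0$. In both cases \eqref{eq:ratio} converges to $1-2aJ(\lambda)$: this is clear if $\lambda=0$, and it follows from \eqref{eq:pohoG} otherwise.

We go back to the ball. We have $M_\eps=\omega\int e^{-at}\fe$, so $\re/M_\eps\to\beta/\omega$ by \eqref{eq:conv}. Proposition \ref{prop:mass} then gives $\ue/M_\eps\to\gr_\lambda$, and
$$\frac{\eps}{M_\eps^2}\int_B|x|^{\eps-s}\ue^{\crit}dx=\frac{\omega\eps}{M_\eps^2}\int e^{-\eps t}\ve^{\crit}\ \longrightarrow\ \frac{\crit\beta^2}{2\omega}\big(1-2aJ(\lambda)\big)=-\crit a\,m(\lambda).$$
As $\crit a=n-s$, Theorem \ref{th:blow} is proved.

\step{7.4} Let $0\leq\lambda\leq\ls$. We claim that \eqref{eq:v} has no positive solution when $\eps=0$.

\begin{proof}
Suppose that $v$ is one, and let $f:=v^{\crit-1}\in H^1_0(0,\infty)$. Then $G_\lambda f=v$, so the derivative in \eqref{eq:deriv} equals $2\int v^{\crit-1}v'=0$.

We now bound this derivative from below. The function $e^{at}b(t)$ is nondecreasing, so $b(t+y)\geq e^{-ay}b(t)$ for $y\geq0$. We combine this with \eqref{eq:shift}, \eqref{eq:kernel} and the monotonicity of $\Lambda_\lambda$. For $h>0$ we obtain
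\begin{align*}
G_\lambda(t+h,\tau+h)-G_\lambda(t,\tau)&\geq b(t)b(\tau)\left(\int_0^he^{-2ay}dy+(e^{-2ah}-1)\Lambda_\lambda(t,\tau)\right)\\
&=\frac{1-e^{-2ah}}{2a}\,b(t)b(\tau)\big(1-2a\Lambda_\lambda(t,\tau)\big).
\end{align*}
We multiply by $f(t)f(\tau)/h$, integrate, and let $h\to0^+$. This gives
$$0\geq\iint\big(1-2a\Lambda_\lambda(t,\tau)\big)\,b(t)f(t)\,b(\tau)f(\tau)\,dt\,d\tau.$$
By \eqref{eq:below}, the integrand is positive everywhere. This is a contradiction.
\end{proof}

\step{7.5} We prove Theorems \ref{th:ps} and \ref{th:sharp}. If $\lambda<0$ and $\eps=0$, then \eqref{eq:poho} forces $v\equiv0$. If $0\leq\lambda\leq\ls$ and \eqref{eq:main} had a nontrivial radial solution, Theorem \ref{th:sign} would give a positive one for some $\lambda'\in[0,\ls]$. Step 7.4 excludes this, and part (i) of Theorem \ref{th:sharp} follows.

Let now $\ls<\lambda<\lambda_1$, and take $\ve$ and $v_0$ from Proposition \ref{prop:sub}. Suppose that $v_0\equiv0$. Since $\lambda>0$, Theorem \ref{th:blow} gives $n<4k$ and $m(\lambda)\leq0$. By Proposition \ref{prop:mass}, this means that $\lambda\leq\ls$, a contradiction. So $v_0\not\equiv0$, and Proposition \ref{prop:sub} gives part (ii).

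Finally, $\ls>0$ if and only if $n<4k$. Theorem \ref{th:ps} follows.

\step{7.6} We prove Corollary \ref{coro}. Let $s=0$. We use the following known facts.
\begin{itemize}
\item[(a)] Weak solutions of \eqref{eq:main} belong to $C^{2k}(\overline B)$, and they vanish identically if $\lambda<0$ (see \cite{ps1} and \cite[Chapter 7]{ggs}).
\item[(b)] Let $\phi:[0,\infty)\to\rr$ be continuous and nondecreasing, with $\phi(0)\geq0$. Then every bounded positive solution $u\in\hk$ of $(-\Delta)^ku=\phi(u)$ is radial (Berchio-Gazzola-Weth \cite{bgw}).
\item[(c)] The Dirichlet Green's function of $(-\Delta)^k$ is positive on $B\times B$ (Boggio \cite{bo}). By the Neumann series, so is that of $(-\Delta)^k-\lambda$ for $0\leq\lambda<\lambda_1$.
\item[(d)] The constant $S$ is achieved in $\rn$ by a radial function (Lieb \cite{li}). By density and scaling, $\mu_{0,0}=S$.
\end{itemize}
Testing \eqref{eq:main} against the first eigenfunction excludes positive solutions for $\lambda\geq\lambda_1$. The first assertion of the corollary then follows from (a), (b) and Theorem \ref{th:sharp}.

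Let $S_\lambda$ be the infimum in \eqref{def:mu}, taken over all of $\hk\setminus\{0\}$. Suppose that $S_{\ls}<S$. We argue as in \cite[Lemma 1.2]{bn}. Take a minimizing sequence $u+w_j$, normalized in $L^{\crit}(B)$, with $w_j\rightharpoonup0$ in $\hk$. The Brezis-Lieb lemma gives $1\leq\Vert u\Vert_{\crit}^2+\Vert w_j\Vert_{\crit}^2+o(1)$, while
$$S_{\ls}+o(1)\geq S_{\ls}\Vert u\Vert_{\crit}^2+S\Vert w_j\Vert_{\crit}^2.$$
As $0<S_{\ls}<S$, we get $w_j\to0$ in $L^{\crit}(B)$, and $u$ is a minimizer. By (c), the argument of Proposition \ref{prop:sub} shows that a multiple of $u$ is a positive solution of \eqref{eq:main} with $\lambda=\ls$. This contradicts the first assertion. Hence $S_{\ls}\geq S$, which is the stated inequality.

If $\lambda>\ls$, choose $\lambda'\in(\ls,\min(\lambda,\lambda_1))$. Testing with a minimizer for $\mu_{0,\lambda'}$ and using (d), we get $S_\lambda<\mu_{0,\lambda'}\leq\mu_{0,0}=S$. So the inequality fails with $\lambda$ in place of $\ls$, and the corollary is proved.

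\section{Appendix: Decay of weak solutions}

We prove here the estimate used in Step 3.3. In terms of the ball, it says that radial solutions of \eqref{eq:main} are continuous at the origin.

\begin{prop}\label{prop:app}
Let $v$ solve \eqref{eq:v} with $\eps=0$ and $\lambda\in\rr$. Then $|v|\leq Cb$, and $v/b$ has a finite limit at infinity.
\end{prop}

\begin{proof}
We have $v=G(Qv)$, where $Q:=\lambda E+|v|^{\crit-2}$ is bounded and tends to $0$ at infinity. Fix $\gamma\in(0,a)$ so close to $a$ that $\gamma+2k>a$ and $(\crit-1)\gamma>a$. For $N>0$, the bounded weight $\chi_N(t):=e^{\gamma\min(t,N)}$ satisfies $\chi_N(t)\leq e^{\gamma|t-\tau|}\chi_N(\tau)$. By \eqref{eq:Gexp}, there is $C_1$, independent of $N$, such that
$$\Vert\chi_Nv\Vert_\infty\leq C_1\Vert\chi_NQv\Vert_\infty.$$
Choose $R$ such that $C_1|Q|\leq\frac12$ on $[R,\infty)$. Then
$$\Vert\chi_Nv\Vert_\infty\leq\frac12\Vert\chi_Nv\Vert_\infty+C_1e^{\gamma R}\Vert Qv\Vert_\infty.$$
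We absorb the first term on the right and let $N\to\infty$, which gives $v=O(e^{-\gamma t})$. By the choice of $\gamma$, the function $\Gamma_0Qv$ is integrable. The proposition now follows from \eqref{eq:lim}.
\end{proof}

\end{document}
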